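\documentclass[twoside,a4paper,reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,mathrsfs,array}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newcommand{\ovl}{\overline}
\newcommand{\kb}{\overline{k}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\Ru}{\mathscr{R}_u}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sm}{\mathrm{sm}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
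\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\begin{document}

\title[Maximal smooth subgroups over imperfect fields]{The maximal smooth subgroups of simple and pseudo-simple groups over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a separably closed field of characteristic $p\geq 5$. We classify the maximal smooth subgroups of positive dimension of the adjoint simple $k$-groups, extending the classification of Dynkin, Seitz, Testerman and Liebeck--Seitz to imperfect fields. The classical groups acquire one new family, and the exceptional groups acquire exactly four. Three of the four consist of purely inseparable Weil restrictions of $\PGL_2$; they occur in $E_7$ for $p=5,7$ and in $E_8$ for $p=5$. The fourth consists of commutative wound unipotent subgroups of dimension $24$ in $E_8$ for $p=5$. We deduce a description of the maximal smooth subgroups of positive dimension of every pseudo-simple $k$-group. Our main tool attaches an oper to any subgroup that ceases to be irreducible over a field extension of degree $p$.
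\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Most questions about the subgroups of a simple algebraic group begin with its maximal subgroups. Over an algebraically closed field, those of positive dimension are known through the work of Dynkin \cite{Dy}, Seitz \cite{Se1,Se2}, Testerman \cite{Te} and Liebeck--Seitz \cite{LS1,LS2}. By the theorem of Borel and Tits \cite{BT}, each of them is parabolic or has reductive identity component.

Bate, Martin, R\"ohrle and Sercombe \cite{BMRS} took up the corresponding problem for a pseudo-reductive group $G$ over a field $k$. Let $k'/k$ be the minimal field of definition of the geometric unipotent radical of $G$, and put $G'=G_{k'}/\Ru(G_{k'})$. They compare the maximal smooth subgroups of $G$ with those of the reductive group $G'$ \cite[Thm.\ 1.5]{BMRS}. However, $k'$ is imperfect whenever $G$ is not reductive, and then the classical lists do not give all the maximal subgroups of $G'$, even if $k'$ is separably closed \cite[Ex.\ 5.2]{BMRS}. The classifications over general fields in \cite{Sr,GSV} concern subgroups of maximal rank, which do not detect this difficulty.

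In this paper we find all the missing subgroups of positive dimension in characteristic $p\geq5$. Unless we say otherwise, $k$ is separably closed of characteristic $p\geq 5$.

\begin{defn}
Let $G$ be a reductive $k$-group and let $l/k$ be a field extension. A subgroup of $G(k)$, or a smooth subgroup of $G$, is \emph{irreducible over $l$} if it lies in no proper parabolic subgroup of $G_l$. It is \emph{fragile} if it is irreducible over $k$ but not over $\kb$. A smooth subgroup $H$ is \emph{geometrically maximal} if $H_{\kb}$ is a maximal smooth subgroup of $G_{\kb}$.
\end{defn}

In an adjoint simple group, every maximal smooth subgroup is geometrically maximal or fragile, and the conjugacy classes of the first kind are the same as over $\kb$ (Proposition~\ref{prop:geom}). Our main theorem determines those of the second kind in the exceptional groups.

\begin{thm}\label{thm:exc}
Let $G$ be an adjoint simple $k$-group of exceptional type. The maximal smooth subgroups of $G$ of positive dimension are the geometrically maximal ones, listed in \cite{LS2}, and the subgroups in Table~\ref{tab:main}.
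\end{thm}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{cclll}
\hline
$G$ & $p$ & subgroup & parameter & $G(k)$-conjugacy classes\\
\hline
$E_7$ & $5$ & $R_{k(y)/k}(\PGL_2)$ & $y\in k^{1/5}\setminus k$ & one for each $\PGL_2(k)$-orbit of $y$\\
$E_7$ & $7$ & $R_{K/k}(\PGL_2)$ & $[K:k]=7$ & one for each $K$\\
$E_8$ & $5$ & $R_{k(a^{1/5})/k}(\PGL_2)$ & $a\in k\setminus k^5$ & one for each $\langle a\rangle\subseteq k^\times/k^{\times5}$\\
$E_8$ & $5$ & $W_{a,b}$ & $[k(a^{1/5},b^{1/5}):k]=25$ & see below\\
\hline
\end{tabular}
\medskip
\caption{The fragile maximal subgroups of the exceptional groups}\label{tab:main}
\end{table}

The first three rows are constructed in Examples~\ref{ex:E7} and \ref{ex:E8}; in the first, $\PGL_2(k)$ acts by fractional linear transformations. The group $W_{a,b}$ is the largest smooth subgroup centralising an explicit element $u_{a,b}$ of order $5$ (Section~\ref{sec:unip}). It is commutative and wound unipotent of dimension $24$, and its conjugacy class determines the field $k(a^{1/5},b^{1/5})$. Thus $E_7$ and $E_8$ have infinitely many classes of maximal smooth subgroups of positive dimension whenever $k$ is imperfect of characteristic $5$, although $5$ is a very good prime for $E_7$.

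The proof is compatible with Galois descent, and gives a form of the Borel--Tits dichotomy over any field.

\begin{thm}\label{thm:anyfield}
Let $k_0$ be an arbitrary field of characteristic $p\geq5$, with separable closure $k$. Let $G$ be an adjoint absolutely simple $k_0$-group of exceptional type, and let $H$ be a maximal smooth subgroup of $G$ of positive dimension. Then $H$ is parabolic, or $H^\circ$ is reductive, or $H_k$ occurs in Table~\ref{tab:main}.
\end{thm}

Next let $\widehat G$ be $\GL(V)$, $\Sp(V)$ or $\SO(V)$, where $\dim V$ is at least $2$, $4$ or $7$ respectively, and let $G$ be its adjoint group. Suppose $\dim V=mp$, with $m\geq3$ in the orthogonal case, and let $[K:k]=p$. Identify $V$ with $K^m$, and use a nonzero $k$-linear map $K\to k$ to transfer bilinear forms. This embeds $R_{K/k}(\GL_m)$, $R_{K/k}(\Sp_m)$ or $R_{K/k}(\SO_m)$ in $\widehat G$. Let $H_K$ be its image in $G$.

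\begin{thm}\label{thm:classical}
The maximal smooth subgroups of positive dimension of an adjoint classical group $G$ are the geometrically maximal ones and the groups $H_K$. The latter form one conjugacy class for each $K$.
\end{thm}

The groups $H_K$ are inseparable analogues of Aschbacher's field extension subgroups \cite{As}; for overgroups of such subgroups in abstract linear groups, see \cite{Li}.

We now return to the setting of \cite{BMRS}. Let $G$ be pseudo-simple, let $G^{\ad}$ be the adjoint group of $G'$, and let $j\colon G\to R_{k'/k}(G^{\ad})$ be the natural map. If $k\subseteq l\subseteq k'$ and $G_0$ is an $l$-descent of $G^{\ad}$, then $R_{l/k}(G_0)$ is a subgroup of $R_{k'/k}(G^{\ad})$. We write $Z^{\Sm}$ for the largest smooth subgroup of a group scheme $Z$.

\begin{thm}\label{thm:pseudo}
Let $G$ be a pseudo-simple $k$-group. Every maximal smooth subgroup of $G$ of positive dimension has one of the following forms:
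\begin{itemize}
\item[(a)] $j^{-1}(R_{k'/k}(H'))^{\Sm}$, where $H'\subseteq G^{\ad}$ is one of the maximal subgroups given by Theorems~\ref{thm:exc} and \ref{thm:classical} over $k'$;
\item[(b)] $j^{-1}(R_{l/k}(G_0))^{\Sm}$, where $k\subseteq l\subseteq k'$, $[k':l]=p$ and $G_0$ is an $l$-descent of $G^{\ad}$.
\end{itemize}
Conversely, all these subgroups are maximal smooth of positive dimension, except possibly in \textup{(a)} when $G^{\ad}=\PGL_{mp}$, $m\leq2$ and $H'=H_K$.
\end{thm}

This includes simple groups of every isogeny type. The final exception is needed: in $\SL_p$ the subgroup in question is trivial, and in $\SL_{2p}$ it lies in $\Sp_{2p}$. We do not treat finite maximal subgroups or the characteristics $2$ and $3$, and we leave open one point about conjugacy among the groups $W_{a,b}$ (Question~\ref{qn}).

The closest precedents for Table~\ref{tab:main} are in Lie algebra theory. Premet and Stewart \cite{PS} found maximal subalgebras of $\mathfrak e_7$ with socle $\mathfrak{sl}_2\otimes\kb[x]/(x^p)$ for $p=5,7$, and they note that subalgebras with this socle exist in $\mathfrak e_8$ for $p=5$. Premet \cite{Pr} found a maximal subalgebra of $\mathfrak e_8$ for $p=5$ with abelian nilradical of dimension $24$. These results suggest where to look, but our proofs do not use them. Fragile unipotent elements were discovered by Tits \cite{Ti} and studied by Gille \cite{Gi}; other fragile subgroups appear in \cite{BMR1,Uc}.

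Our method is as follows. If $[K:k]=p$, then $G(k)$ is the stabiliser in $G(K)$ of a connection. Suppose a subgroup is irreducible over $k$ but not over $K$. We maximise the norm of a cocharacter that it preserves, subject to Griffiths transversality. At a maximum the connection becomes an oper, and the subgroup is controlled by the centraliser of a single nilpotent element. The extremal choice is inspired by Kempf \cite{Ke} and Simpson \cite{Si}. Opers and their normal forms come from \cite{DS,BD}, with general parabolic subgroups treated in \cite{CS}, and the word ``dormant'' is Mochizuki's \cite{Mo}.

Section~\ref{sec:prelim} collects background, including the data that we take from published tables. Section~\ref{sec:classical} proves Theorem~\ref{thm:classical}. We construct the opers in Section~\ref{sec:opers}, and apply them to unipotent subgroups in Section~\ref{sec:unip} and to perfect subgroups in Section~\ref{sec:perfect}. The other three theorems are proved in Section~\ref{sec:max}.

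\section{Preliminaries}\label{sec:prelim}

\subsection{Some structure theory}
All algebraic groups are affine, and reductive and pseudo-reductive groups are connected. Centralisers, normalisers and stabilisers are scheme-theoretic. We write $\g=\Lie G$. A rational cocharacter $\lambda$ of a reductive group $G$ gives a grading $\g=\bigoplus\g(\lambda,i)$ and a parabolic subgroup $P_\lambda=L_\lambda\ltimes U_\lambda$ with Lie algebra $\g(\lambda,\geq0)$.

Let $\F\subseteq k$ be the algebraic closure of $\F_p$. We fix an $\F$-structure on each reductive $k$-group, and call an object \emph{constant} if it is defined over $\F$. Every finite extension of $k$ is separably closed and is a tower of extensions of degree $p$. The $k$-points of a smooth $k$-scheme are dense. In particular, two $k$-objects that are conjugate over $\kb$ and have smooth stabiliser are conjugate over $k$. We use this repeatedly, along with the following facts, in which $G$ is reductive.

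\begin{itemize}
\item[(F1)] A maximal torus of any algebraic $k$-group remains maximal after field extension \cite[C.4.4]{CGP}. So if $G$ is semisimple, a subgroup that is irreducible over $k$ centralises no nontrivial torus of $G_{\kb}$.

\item[(F2)] The normaliser in $G$ of a subgroup of multiplicative type, or of a finite subgroup of order prime to $p$, is smooth with reductive identity component \cite[A.8.10, A.8.12]{CGP}. A toral subalgebra of $\g$ is the Lie algebra of a subgroup $\mu_p^r$ of a maximal torus.

\item[(F3)] A unipotent subgroup $N$ of $G(k)$ is \emph{embeddable} if it lies in the unipotent radical of a parabolic $k$-subgroup. This parabolic subgroup can then be chosen stable under all automorphisms preserving $N$. Over a general field, embeddability is unaffected by separable extension \cite[\S\S2--3]{BT}. If $p$ is not a torsion prime for $\DD(G)$, every unipotent subgroup is embeddable \cite{Ti}. Here $p\geq5$ is a torsion prime only if it divides the order of the fundamental group, or if $p=5$ and there is a factor $E_8$. Every unipotent subgroup is also embeddable if $G$ is simply connected and $[k:k^p]\leq p$ \cite{Gi}.

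\item[(F4)] $G$-complete reducibility over a field passes to its separable closure \cite[Thm.\ 1.1]{BMR2} and to normal subgroups \cite[Prop.\ 3.5]{Uc}. A smooth subgroup of $G_{\kb}$ that is irreducible over $\kb$ has reductive identity component and is conjugate to a constant subgroup (\cite[Thm.\ 10.3]{Ma} and \cite[Thm.\ 3.1]{BMR1}).

\item[(F5)] All centralisers in $G$ are smooth if $p$ is very good for $G$, or if $G$ is a proper Levi subgroup of an adjoint exceptional group \cite[Thm.\ 1.1]{He}.

\item[(F6)] $G$ has no nontrivial normal unipotent subgroup scheme \cite{Va}. So if a smooth connected group maps onto $G$ with unipotent kernel, this kernel is a descent of its geometric unipotent radical.

\item[(F7)] Let $Y$ be pseudo-reductive. Then $\DD(Y)$ is perfect and has no nontrivial central torus, and it contains all tori of $Y$ if $Y$ has no nontrivial central torus \cite[1.2.5, 1.2.6]{CGP}. The group $Y$ has a Levi subgroup with the same root system \cite[2.3.10, 3.4.6]{CGP}, and $Y$ is reductive if its Cartan subgroups are tori \cite[11.1.1]{CGP}. If $Y$ is pseudo-simple, it is a central quotient of $R_{k'/k}(\widetilde Y)$, where $k'$ is as in the introduction and $\widetilde Y$ is the simply connected cover of $Y_{k'}/\Ru(Y_{k'})$ \cite[5.1.1, 5.3.8]{CGP}.
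\end{itemize}

By (F7), a perfect pseudo-reductive group with Levi subgroup $\PGL_2$ is isomorphic to $R_{k'/k}(\PGL_2)$. All automorphisms of this group are inner \cite[A.5.14]{CGP}. Its Levi subgroups correspond to $k$-descents of $\PGL_{2,k'}$, so they are all conjugate. Recall also that a proper smooth subgroup of positive dimension in a pseudo-simple group lies in a maximal smooth subgroup \cite[Rem.\ 5.1]{BMRS}.

\begin{prop}\label{prop:geom}
Let $G$ be adjoint simple. A maximal smooth subgroup of $G$ that is not fragile is geometrically maximal and is conjugate to a constant subgroup. Base change gives a bijection from the $G(k)$-classes of geometrically maximal subgroups to the $G(\kb)$-classes of maximal smooth subgroups of $G_{\kb}$.
\end{prop}

\begin{proof}
Everything is clear for parabolic subgroups, so let $H$ be maximal smooth and irreducible over $\kb$. We claim that any smooth subgroup conjugate to $H$ over $\kb$ is conjugate to it over $k$. If $H$ normalises a nonzero toral subalgebra, then it contains a maximal torus by (F2) and maximality, and the claim follows from the conjugacy of maximal tori.

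Otherwise $\Lie Z(H^\circ)=0$, so $H^\circ$ is semisimple and its infinitesimal automorphisms are inner. The restricted Lie algebra $\g^H_{\kb}$ has no nonzero nilpotent element, since the stabiliser of such an element lies in a proper parabolic subgroup \cite{Ke}. Hence $\g^H$ is toral, and so it is zero. Let $x\in\Lie N_G(H)$. After subtracting an element of $\Lie H$ we may assume that $H^\circ$ fixes $x$. Then $\Ad(h)x-x\in\Lie Z(H^\circ)=0$ for all $h\in H(k)$, so $x=0$. Thus $N_G(H)$ is smooth, which proves the claim.

By (F4) we may now take $H$ to be constant. A proper smooth overgroup of $H_{\kb}$ has the form $gQg^{-1}$ with $Q$ constant. The $\F$-variety of all $g$ with $H\subseteq gQg^{-1}$ is nonempty, so it has an $\F$-point. By maximality, $H$ and $Q$ have the same dimension and the same number of components. Hence $H$ is geometrically maximal. The bijection follows from the claim and (F4).
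\end{proof}

\begin{lem}\label{lem:unique}
Work over $\kb$. Let $P$ be a maximal parabolic subgroup of a simple group, and let $Y\subseteq P$ be a smooth subgroup whose image in $P/\Ru(P)$ is irreducible. If $Y$ lies in no Levi subgroup of $P$, then $P$ is the only proper parabolic subgroup containing $Y$.
\end{lem}

\begin{proof}
If $Q$ is another, then the parabolic subgroup $(P\cap Q)\Ru(P)$ equals $P$. So $Q$ contains a Levi subgroup of $P$ and must be opposite to $P$. But then $P\cap Q$ is a Levi subgroup containing $Y$.
\end{proof}

We call a reductive group \emph{small} if its simple factors have types among
\[
A_n\ (n\leq8),\quad B_n\ (n\leq6),\quad C_n\ (n\leq4),\quad D_n\ (n\leq7),\quad G_2,\quad F_4,\quad E_6.
\]
We write $L(n)$ and $T(n)$ for the simple and indecomposable tilting $\SL_2$-modules of highest weight $n$.

\begin{lem}\label{lem:H1}
Let $Y$ be semisimple and let $V$ be a simple $Y$-module with $\dim V\leq8$ and $H^1(Y,V)\neq0$. Then $p=5$, and $Y$ acts through one factor of type $A_1$ as a Frobenius twist of the $8$-dimensional module $L(8)=L(3)\otimes L(5)$.
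\end{lem}

\begin{proof}
By the K\"unneth formula we may take $Y$ simple. Frobenius twists do not change $H^1$, as $p$ is odd \cite[II.10.17, II.12.2]{Ja}. In rank at least $2$, every simple module of dimension at most $8$ is a twist of a simple Weyl module \cite{Lu}, so its $H^1$ vanishes. In rank $1$ the simple modules with nonzero $H^1$ are the twists of $L(2p-2)$, which has dimension $2p-2$.
\end{proof}

\subsection{Nilpotent elements}\label{sec:nilp}
Let $G$ be adjoint of exceptional type and let $0\neq e\in\g$ satisfy $e^{[p]}=0$. After conjugating over $\kb$, we may assume that $e$ is constant and is distinguished in the Lie algebra of a constant Levi subgroup $J$. We label $e$ by its Bala--Carter type, and put $S=Z(J)^\circ$. The prime $p$ is good for $J$, because no distinguished element of $\mathfrak e_8$ has $e^{[5]}=0$ \cite{St}. So there is an optimal homomorphism $\SL_2\to\DD(J)$ for $e$ \cite{Mc}. Its image $X$ provides a cocharacter $\tau$ and elements $h=d\tau(1)$ and $f$ with
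\[
e\in\g(\tau,-2),\qquad f\in\g(\tau,2),\qquad [f,e]=h.
\]
Note that $e$ \emph{lowers} degrees. Let $G_e$ be the stabiliser of $e$, and put
\[
C=(G_e\cap L_\tau)_{\red},\qquad d_m=\dim\g(\tau,m)-\dim\g(\tau,m+2).
\]
The following facts come from \cite[Thm.\ 9.1 and \S22.1]{LS3} and the tables of Jordan blocks on $\g$ in \cite{La,St}. For (N2) one compares $\dim G_e$ with the number of blocks. For (N4) one uses that $d_m$ is the number of blocks of size $m+1$ in characteristic $0$.

\begin{itemize}
\item[(N1)] $(G_e)_{\red}$ is the semidirect product of $C$ and a subgroup of $U_{-\tau}$, and has the same dimension as in characteristic $0$. The group $C^\circ$ is reductive with maximal torus $S$, and $|C/C^\circ|$ is prime to $p$.

\item[(N2)] $G_e$ is smooth unless $G=E_8$, $p=5$ and $e$ has type $A_4+A_3$. When $G_e$ is smooth, $\ad e$ is injective on $\Lie U_\tau$ by (N1).

\item[(N3)] $C^\circ$ is small unless $e$ is a root element of $\mathfrak e_8$. For $G=E_8$ and $p=5$, a factor $A_4$ occurs in $C^\circ$ only when $e$ has type $A_4$; then $C^\circ=\SL_5$ has the same centre as $\DD(J)$. If $C^\circ$ is semisimple and $J$ has a factor $A_{p-1}$, then $e$ appears in Table~\ref{tab:nilp}.

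\item[(N4)] Let $C^\circ$ be semisimple and let $m\geq p$. If $p\geq7$ then $d_m\leq8$. If $p=5$ then $d_m\leq7$, except that in $E_8$ we have $d_6=8$, $11$, $13$ for $e$ of type $D_4(a_1)+A_2$, $A_4$, $A_4+A_2$ respectively. In the first of these cases $C^\circ$ has type $A_2$.
\end{itemize}

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|cc|cccccc}
$G$ & $E_7$ & $E_7$ & $E_8$ & $E_8$ & $E_8$ & $E_8$ & $E_8$ & $E_8$\\
$p$ & $5$ & $7$ & $5$ & $5$ & $5$ & $5$ & $7$ & $7$\\
$e$ & $A_4{+}A_2$ & $A_6$ & $A_4$ & $A_4{+}A_2$ & $A_4{+}A_2{+}A_1$ & $A_4{+}A_3$ & $A_6$ & $A_6{+}A_1$\\
$C$ & $\PGL_2$ & $\PGL_2$ & $\SL_5.2$ & $\SO_4$ & $\SL_2$ & $\SL_2$ & $\SO_4$ & $\SL_2$
\end{tabular}
\medskip
\caption{The elements in (N3)}\label{tab:nilp}
\end{table}

We need more detail in the non-smooth case. Part (i) below also appears in \cite{Pr}.

\begin{lem}\label{lem:A4A3}
Let $G=E_8$ and $p=5$, and let $e$ have type $A_4+A_3$. Let $\sigma\colon\Gm\to S$ be an isomorphism and put $\lambda=\tau+\sigma$.
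\begin{itemize}
\item[(i)] $\g_e/\Lie((G_e)_{\red})$ has dimension $2$, with $(\tau,\sigma)$-weights $(1,\pm1)$.
\item[(ii)] The $\lambda$-weights of $\g$ are even and at most $10$. We have $\dim\g(\lambda,10)=4$ and $\dim U_\lambda=104$. The kernel of $\ad e$ on $\Lie U_\lambda$ has dimension $5$ and lies in $\g(\lambda,2)$.
\item[(iii)] $B=L_\lambda\cap P_{-\tau}$ is a Borel subgroup of $L_\lambda$. If $0\neq x_1\in\g_e$ has weight $(1,-1)$, then $\ad x_1$ is injective on $\Lie\Ru(B)$.
\end{itemize}
\end{lem}

\begin{proof}
The group $X$ acts on the natural modules of the two factors of $J$ as $V=L(4)$ and $V'=L(3)$. For $i=1,\dots,5$, the $X$-module $\g(\sigma,\pm i)$ is respectively
\begin{gather*}
\Lambda^2V\otimes V'=T(9)\oplus T(7)\oplus T(5)^2,\qquad V\otimes\Lambda^2V'=T(8)\oplus T(6)\oplus T(4)^2,\\
V\otimes V'=T(7)\oplus T(5),\qquad \Lambda^2V=T(6),\qquad V'=T(3).
\end{gather*}
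The kernel of $e$ on $T(n)$ has the weight $-n$, together with $n-8$ if $5\leq n\leq9$. On $\g(\sigma,0)=\Lie J$ the kernel has dimension $8$ and non-positive $\tau$-weights. So $\dim\g_e=50$, and the only weights of $\g_e$ with $\tau>0$ are $(1,\pm1)$. Since $\dim G_e=48$, we get (i).

The weights of $\g_e$ with $\lambda>0$ are $(2-i,i)$ for $1\leq i\leq5$. The weights of $\g(\lambda,10)$ are $(10-i,i)$ for $1\leq i\leq4$. Each has multiplicity one. The group $L_\lambda$ has no root with $\tau=0$, and it has $7,5,3,1$ roots with $\tau=1,2,3,4$. So $\dim L_\lambda=40$. This gives (ii), and shows that $B$ is a Borel subgroup. The seven roots with $\tau=1$ are the simple roots of the opposite Borel subgroup.

Let $v_0\in V$ and $w_0\in V'$ be lowest weight vectors, and put $v_i=f^{(i)}v_0$ and $w_i=f^{(i)}w_0$. Up to a scalar,
\[
x_1=f^{(5)}(v_0\wedge v_1\otimes w_0)=\sum_{i<i',\ i+i'+n=6}(i'-i)\,v_i\wedge v_{i'}\otimes w_n.
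\]
All seven coefficients are nonzero, so $x_1$ is regular nilpotent in $\Lie L_\lambda$. Its centraliser is smooth by (F5) and lies in the Borel subgroup opposite to $B$. This proves (iii).
\end{proof}

\section{Classical groups}\label{sec:classical}

We use the notation of Theorem~\ref{thm:classical}.

\begin{lem}\label{lem:classical}
Let $\Gamma\subseteq\widehat G(k)$ be fragile. Then $V=V_1\oplus\dots\oplus V_r$, where the $V_i$ are pairwise non-isomorphic simple $\Gamma$-modules. In the linear case $r=1$; otherwise the $V_i$ are nondegenerate and mutually orthogonal. Each $E_i=\End_\Gamma(V_i)$ is a field, and $E_i\neq k$ for some $i$. The form on $V_i$, if any, is the transfer of a $\Gamma$-invariant $E_i$-bilinear form.

In particular, no reductive subgroup of $\widehat G$ is fragile. If some perfect smooth connected subgroup is fragile, then $\dim V\geq2p$, and $\dim V\geq3p$ in the orthogonal case.
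\end{lem}

\begin{proof}
A finite-dimensional division algebra over $k$ is a purely inseparable field extension, and this settles the first assertion in the linear case. In the other cases no nonzero submodule is totally singular, so $V$ is an orthogonal sum of nondegenerate simple modules. The adjoint involution of $E_i$ is trivial, as $E_i/k$ is purely inseparable; hence the form is a transfer. Since every element of $E_i$ is a square, two isomorphic summands would contain a totally singular diagonal. If all $E_i$ were $k$, then every submodule of $V_{\kb}$ would be a sum of some of the $(V_i)_{\kb}$, and $\Gamma$ would not be fragile.

Simple modules for a split reductive group are absolutely simple. A perfect smooth connected group has no nontrivial homomorphism to $R_{E/k}(\GL_1)$ or $R_{E/k}(\mathrm O_2)$. The last assertions follow.
\end{proof}

\begin{lem}\label{lem:over}
Let $Y=H_K$, or let $\widehat G=\GL(V)$, $m\geq3$ and let $Y$ be the image of $R_{K/k}(\SL_m)$. Then every proper smooth subgroup of $G$ containing $Y$ lies in $H_K$.
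\end{lem}

\begin{proof}
Let $H$ be such a subgroup. The module $V$ is simple for the preimage of $Y$, with endomorphism ring $K$. So $H$ is irreducible over $k$, and if it is fragile then $H\subseteq H_K$ by Lemma~\ref{lem:classical}. Otherwise $H^\circ$ is reductive. It therefore suffices to show that a reductive subgroup containing $Y$ equals $G$.

If $m=1$, then $Y(k)=K^\times/k^\times$ is unipotent and not embeddable. By (F3), $p$ is a torsion prime for any reductive subgroup of $\PGL_p$ containing $Y$, so this subgroup is $\PGL_p$.

Let $m\geq2$, and let $Q\subseteq\widehat G$ be the connected preimage of our reductive subgroup. Let $S$ be a maximal torus of $\Sp_m$ or $\SO_m$; in the linear case use $\SL_m$ if $m\geq3$ and $\GL_2$ if $m=2$. Then $S(K)\subseteq Q(k)$, and the $S$-weight spaces $V_\chi$ are $K$-lines. If $\chi\neq0$, the case $m=1$ shows that a unique simple factor $A_\chi$ of $Z_Q(S)$ acts nontrivially on $V_\chi$, and that it induces $\SL(V_\chi)$.

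If $\chi'\neq\pm\chi$ is another weight, then $A_\chi$ acts trivially on $V_{\chi'}$. For $\chi'\neq0$ this is because the maps from $S(K)$ to $\PGL(V_\chi)$ and $\PGL(V_{\chi'})$ have different kernels. For $\chi'=0$ it is because $V_0$ is self-dual of dimension $p$. Now the weight space of $\Lie\widehat G$ for $\chi-\chi'$ is $\Hom(V_{\chi'},V_\chi)$. Its intersection with $\Lie Q$ is $A_\chi$-stable and contains an isomorphism, so it is the whole space. These weight spaces generate $\Lie\DD(\widehat G)$, except in the symplectic case with $m=2$. There we use instead the weight spaces $\mathrm{Sym}^2V_{\pm\chi}$, which are simple $A_\chi$-modules meeting $\Lie Q$ nontrivially. In all cases $Q\supseteq\DD(\widehat G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
By Proposition~\ref{prop:geom} we need only consider a fragile maximal smooth subgroup $H$. Apply Lemma~\ref{lem:classical} to its preimage. If $r>1$ then $H$ is the stabiliser of $V_1$, so it is conjugate to a constant subgroup and cannot be fragile. Thus $r=1$. Choosing $K\subseteq E_1$ of degree $p$ over $k$, we get $H\subseteq H_K$. Here $m\geq3$ in the orthogonal case, since $\SO_1(K)$ and $\SO_2(K)$ do not act irreducibly.

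The groups $H_K$ are maximal by Lemma~\ref{lem:over}, and $H_K$ determines $K$. Two nondegenerate forms of the same kind on $K^m$ are isometric. In the orthogonal case a $K$-reflection has determinant $-1$ on $V$. So there is one class for each $K$.
\end{proof}

\section{Opers}\label{sec:opers}

\subsection{The oper of a fragile subgroup}
Let $K=k(t)$ have degree $p$ over $k$ and put $\partial=d/dt$. Let $G$ be reductive. A \emph{connection} is an expression $\nabla=\partial+x$ with $x\in\g_K$; it acts on $\g_K$ as $\partial+\ad x$. The group $G(K)$ acts by \emph{gauge transformations}
\[
g\cdot(\partial+x)=\partial+\Ad(g)x-\partial(g)g^{-1}.
\]
We call $\nabla$ \emph{dormant} if $\nabla=g\cdot\partial$ for some $g\in G(K)$. Then $\nabla^p=0$ on $\g_K$, and the stabiliser of $\nabla$ in $R_{K/k}(G_K)$ is $G^\nabla=gGg^{-1}$. We use $g$ to identify subgroups of $G$ with subgroups of $G^\nabla$; this is well defined up to conjugacy. If $P$ is a parabolic $k$-subgroup and $x\in\Lie P_K$, then $\partial$ kills the point $g^{-1}P$ of $(G/P)(K)$, so this point is $k$-rational.

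\begin{defn}
Let $\lambda$ be a constant rational cocharacter of $G$. A \emph{$\lambda$-oper} is a dormant connection $\nabla=\partial+x$ with $x\in\g_K(\lambda,\geq-2)$. Its \emph{symbol} is the component of $x$ in degree $-2$. We write $M(\nabla)$ for the smooth subgroup of $G^\nabla$ with group of $k$-points $G^\nabla(k)\cap P_\lambda(K)$.
\end{defn}

The group $P_\lambda(K)$ permutes the $\lambda$-opers, and acts on their symbols through the projection $\pi\colon P_\lambda\to L_\lambda$. Let $\nabla$ have symbol $e$, and let $1\neq u\in U_\lambda(K)$ have leading term $y\in\g_K(\lambda,i)$. Then
\begin{equation}\label{eq:lead}
u\cdot\nabla\equiv\nabla+[y,e]\pmod{\g_K(\lambda,>i-2)}.
\end{equation}

Fix a constant maximal torus $T$ and a Weyl-invariant inner product on its cocharacters.

\begin{lem}\label{lem:extremal}
Let $G$ be semisimple, and let $\Gamma\subseteq G(k)$ be irreducible over $k$ but not over $K$. Then $\Gamma\subseteq M(\nabla)(k)$ for some $\lambda\neq0$ and some $\lambda$-oper $\nabla$ whose symbol $e$ has the following property:
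\begin{itemize}
\item[$(*)$] if $\mu\neq0$ is a rational cocharacter of $L_\lambda$ over $K$ with $\pi(\Gamma)\subseteq P_\mu$ and $e\in\g_K(\mu,\geq0)$, then $(\lambda,\mu)<0$.
\end{itemize}
\end{lem}

\begin{proof}
For $g\in G(K)$, let $\Pi_g$ be the set of real cocharacters $\lambda$ of $T$ such that $g\Gamma g^{-1}\subseteq P_\lambda(K)$ and $g\cdot\partial-\partial\in\g_K(\lambda,\geq-2)$. The first condition says that $g\Gamma g^{-1}$ preserves the $\lambda$-filtration of $\g_K$. So each $\Pi_g$ is cut out by some members of a fixed finite list of rational linear inequalities, and only finitely many polyhedra $\Pi_g$ occur.

If $\Pi_g$ contained a ray with direction $\mu$, then $g\cdot\partial-\partial$ would lie in $\Lie(P_\mu)_K$. So $g^{-1}P_\mu g$ would be a proper parabolic $k$-subgroup containing $\Gamma$. Hence every $\Pi_g$ is bounded. Some $\Pi_g$ is nonzero, because $\Gamma$ is not irreducible over $K$ and the second condition holds for all small $\lambda$.

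Choose $g$ and $\lambda\in\Pi_g$ with $\|\lambda\|$ maximal, and put $\nabla=g\cdot\partial$. Then $\lambda$ is a vertex, so it is rational. Given $\mu$ as in $(*)$, apply a gauge transformation from $L_\lambda(K)$ to make $\mu$ a cocharacter of $T$. Then $\lambda+\epsilon\mu\in\Pi_g$ for small $\epsilon>0$. Hence $\|\lambda+\epsilon\mu\|\leq\|\lambda\|$, which gives $(\lambda,\mu)<0$.
\end{proof}

For the rest of this section $G$ is adjoint of exceptional type, and we use the notation of \S\ref{sec:nilp}.

\begin{prop}\label{prop:oper}
In Lemma~\ref{lem:extremal} we have $e\neq0$ and $e^{[p]}=0$, and we may choose $\lambda$ and $\nabla$ so that one of the following holds.
\begin{itemize}
\item[(a)] $e$ is constant and $\lambda=\tau$. The subgroup $\pi(\Gamma)$ of $C(K)$ lies in no $P_\mu$ with $\mu$ a nontrivial cocharacter of $C_K$.
\item[(b)] $G=E_8$, $p=5$, the pair $(e,\lambda)$ is conjugate over $\kb$ to the pair in Lemma~\ref{lem:A4A3}, and $\Gamma\subseteq U_\lambda(K)$.
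\end{itemize}
\end{prop}

\begin{proof}
Taking $\mu=\lambda$ in $(*)$ shows that $e\neq0$. The lowest term of $\nabla^p$ is $(\ad e)^p$, so $e^{[p]}=0$. Let $e_0$ be a constant conjugate of $e$, with associated $\tau$ and $S$ inside $T$. Then $S\tau(\Gm)$ is a maximal torus of the stabiliser of the line through $e_0$. So $(e,\lambda)$ is conjugate over $\kb$ to $(e_0,\tau+\nu)$ for a rational cocharacter $\nu$ of $S$. After a constant gauge transformation, $\lambda=\tau+\nu$ and $e\in L(\kb)e_0$, where $L=L_\lambda$. Note that $\tau$ is orthogonal to all cocharacters of $S$, and hence of $C$, since it takes values in $\DD(J)$.

Suppose $e\in L(K)e_0$; then we may take $e=e_0$. By (N1), $\pi(\Gamma)\subseteq L\cap P_{-\tau}=L\cap P_\nu$. As $\nu$ fixes $e$ and $(\lambda,\nu)=\|\nu\|^2$, property $(*)$ forces $\nu=0$. A second application of $(*)$ gives (a).

Suppose $e\notin L(K)e_0$. Then $L_{e_0}$ is not smooth. It is the fixed point scheme of a torus acting on $G_{e_0}$, so by (N2) and Lemma~\ref{lem:A4A3}(i) we are in the setting of that lemma with $\nu=\pm\sigma$. We may take $\nu=\sigma$. The group $Z=(L_{e_0})_{\red}$ lies in $S\Ru(B)$ and equals the stabiliser of $e_0$ in $B$. Also $\Lie L_{e_0}=\langle x_1\rangle\oplus\Lie Z$. To prove (b) it suffices to show that $L_e(K)=1$.

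Choose fields $K\subseteq K'\subseteq K''$ with $[K'':K']=p$ such that $e$ is $L$-conjugate to $e_0$ over $K''$ but not over $K'$. Write $e_0=\Ad(g)e$ with $g\in L(K'')$. Let $\partial'$ be the derivation attached to $K''/K'$ and write $g\cdot\partial'=\partial'+y$. This connection and $\partial'$ both kill $e_0$, so $y\in\Lie L_{e_0}$. If $y\in\Lie Z$, then $g^{-1}B$ is a $K'$-point of $L/B$. So some $L(K')$-conjugate of $e$ lies in the $B$-orbit of $e_0$. As $Z$ is smooth, this conjugate lies in $B(K')e_0$, a contradiction.

Hence $\partial'+y$ is a $(-2\tau)$-oper for $L$ whose symbol is a nonzero multiple of $x_1$. If $v\in L_e(K)$, then $gvg^{-1}\in Z(K'')$ fixes this oper. Its component in $S$ fixes $x_1$, so it is trivial. Now \eqref{eq:lead} and Lemma~\ref{lem:A4A3}(iii) give $v=1$.
\end{proof}

\subsection{Automorphisms of opers}
In this subsection $e$ is constant, $G_e$ is smooth, and $\nabla$ is a $\tau$-oper with symbol $ce$ for some $c\in K^\times$. We abbreviate $\g(\tau,i)$ to $\g(i)$. The first lemma is the Drinfeld--Sokolov normal form.

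\begin{lem}\label{lem:DS}
\leavevmode
\begin{itemize}
\item[(i)] $\pi$ induces a closed immersion $M(\nabla)\to R_{K/k}(C_K)$.
\item[(ii)] Let $\mathfrak s$ be a graded complement to $[e,\Lie U_\tau]$ in $\g(\geq-1)$. Then there is a unique $u\in U_\tau(K)$ with $u\cdot\nabla\in\partial+ce+\mathfrak s_K$.
\item[(iii)] Suppose $\nabla\in\partial+ce+\mathfrak s_K$, and let $Q$ be a smooth $k$-subgroup of $C$ that preserves $\mathfrak s$ and has $\Lie Q\subseteq\mathfrak s$. If $g\in M(\nabla)(k)$ and $\pi(g)\in Q(K)$, then $g\in Q(K)$.
\end{itemize}
\end{lem}

\begin{proof}
Recall that $\ad e$ is injective on $\Lie U_\tau$. By \eqref{eq:lead} and its infinitesimal version, the kernel in (i) has trivial Lie algebra and no nontrivial $k$-point. So it is trivial. Part (ii) follows from \eqref{eq:lead} by induction on the degree. In (iii), $Q(K)$ preserves $\partial+ce+\mathfrak s_K$, so $g\pi(g)^{-1}=1$ by the uniqueness in (ii).
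\end{proof}

Let $Y_0\subseteq M(\nabla)$ be semisimple, let $\rho\colon(Y_0)_K\to P_\tau$ be the corresponding homomorphism, and put $\bar\rho=\pi\rho$. By (F6), $\bar\rho$ is a closed immersion. Put $\HH(i)=H^1((Y_0)_K,\g_K(i))$, with the action given by $\bar\rho$. The group $C$ fixes $e$ and $h$, and it fixes $f$ because $\ad e$ is injective on $\g(2)$. So $e,h,f$ act on $\bigoplus_i\HH(i)$.

If $\rho$ is not $U_\tau(K)$-conjugate to $\bar\rho$, conjugate it so that the first degree $i>0$ in which they differ is as large as possible. Their difference in degree $i$ is then a cocycle with nonzero class $\xi\in\HH(i)$. We call $\xi$ a \emph{leading class} of $\rho$.

\begin{lem}\label{lem:class}
Suppose the image of $\bar\rho$ is irreducible in $C^\circ$ over $\kb$. Then $e\xi=0$ for any leading class $\xi$. If $\HH(m)=0$ for all $m\geq p$, then $\rho$ is $U_\tau(K)$-conjugate to $\bar\rho$.
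\end{lem}

\begin{proof}
Write $\rho(y)=u(y)\bar\rho(y)$, and let $\xi(y)$ be the term of degree $i$ in $u(y)$. For $y\in Y_0(k)$ we have $\bar\rho(y)\cdot\nabla=u(y)^{-1}\cdot\nabla$. Let $v$ be the component of $\nabla-\partial$ in degree $i-2$. If $i\neq2$, then \eqref{eq:lead} gives
\[
c[e,\xi(y)]=\Ad(\bar\rho(y))v-v.
\]
If $i=2$, the right side has the extra term $-\partial(\bar\rho(y))\bar\rho(y)^{-1}$. By (F4) and (F5), $\bar\rho$ is $L_\tau(K)$-conjugate to a constant homomorphism. So $\bar\rho(Y_0(k))$ fixes some connection $\partial+w$ with $w\in\g_K(0)$, and the extra term equals $w-\Ad(\bar\rho(y))w$. Since $Y_0(k)$ is dense, $e\xi=0$ in both cases.

It follows that $ef^n\xi=-n(i+n-1)f^{n-1}\xi$ for $n\geq1$. If $i<p$, we deduce that $0\neq f^{p-i}\xi\in\HH(2p-i)$. So the existence of a leading class implies $\HH(m)\neq0$ for some $m\geq p$.
\end{proof}

The next lemma produces the non-reductive subgroups.

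\begin{lem}\label{lem:torus}
Suppose $J$ has a simple factor $A\cong\SL_p$. Let $S_0\subseteq S$ be a one-dimensional torus that contains $Z(A)$, and suppose $S_0(k)$ fixes $\nabla$. Then $\pi(M(\nabla)(k))$ contains $S_0(K)$.
\end{lem}

\begin{proof}
Put $J_0=Z_G(S_0)$. The simple factor of $J_0$ containing $A$ has $\mu_p$ in its centre and rank at most $7$, so it is $A$. The embedding $Z(A)\to S_0\cong\Gm$ is an $n$th power map with $p\nmid n$. Hence $\SL_p\to A$ extends to an isogeny $\phi\colon\GL_p\to S_0A$ that maps the scalars $K^\times$ onto $S_0(K)$.

Write $\nabla=g\cdot\partial$. The embeddings $s\mapsto s$ and $s\mapsto g^{-1}sg$ of $S_0$ in $G$ are defined over $k$ and conjugate over $K$, hence over $k$. So we may take $g\in J_0(K)$. Let $\bar g\in\GL_p(K)$ induce the same automorphism of $A$ as $g$. The component of $e$ in $\Lie A$ is regular, so $g^{-1}(P_\tau\cap A)g$ is the stabiliser of a full flag $(F_i)$ in $K^p$. The oper condition says that $F_i=\langle v,\partial v,\dots,\partial^{i-1}v\rangle$, where $F_1=Kv$. In particular, the coordinates of $v$ form a $k$-basis of $K$.

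For $b\in K^\times$ there is therefore a unique $m_b\in\GL_p(k)$ with $m_bv=bv$. We have $m_b\partial^iv=\partial^i(bv)\equiv b\,\partial^iv$ modulo $F_i$. Hence $g\phi(m_b)g^{-1}=\phi(\bar gm_b\bar g^{-1})$ lies in $M(\nabla)(k)$, and its image under $\pi$ is $\phi(b)$.
\end{proof}

\section{Unipotent subgroups}\label{sec:unip}

By (F3), an adjoint exceptional group has a non-embeddable unipotent subgroup only if $G=E_8$ and $p=5$. We assume this throughout the section. As $5$ is not a torsion prime for any proper Levi subgroup, a unipotent subgroup is embeddable or irreducible over $k$.

Let $\sigma$ be as in Lemma~\ref{lem:A4A3} and put $D=Z_G(\sigma(\mu_5))$. This is a subsystem subgroup $A_4A_4$ with centre $\sigma(\mu_5)$. The centraliser of any subgroup $\mu_5$ is a proper Levi subgroup or a conjugate of $D$. We have $D\cong(\SL_5\times\SL_5)/\{(\zeta,\zeta^n)\mid\zeta\in\mu_5\}$ for some $n$ prime to $5$, so
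\[
D(k)=\{(g_1,g_2)\in\PGL_5(k)^2\mid \det g_2\equiv(\det g_1)^n \bmod k^{\times5}\}.
\]
The elements $\sigma(b^{1/5})$ with $b\in k^\times$ represent the cosets of $D(k)$ in $\PGL_5(k)^2$. For $a,b\in k^\times$, let $g_a$ be the companion matrix of $x^5-a$, and put
\[
u_a=(g_a,g_a^n),\qquad u_{a,b}=\sigma(b^{1/5})\,u_a\,\sigma(b^{1/5})^{-1}\in D(k),\qquad W_{a,b}=Z_G(u_{a,b})^{\Sm}.
\]
Elements of this kind go back to Tits \cite{Ti}. We call $a,b$ \emph{independent} if $[k(a^{1/5},b^{1/5}):k]=25$.

\begin{lem}\label{lem:uab}
An element of order $5$ in $G(k)$ is irreducible over $k$ if and only if it is conjugate to some $u_{a,b}$ with $a,b$ independent. If $a,b$ are not independent, then $u_{a,b}$ is embeddable.
\end{lem}

\begin{proof}
Let $u$ have order $5$ and be irreducible over $k$. No distinguished unipotent element has order $5$ \cite{La}, so $u$ centralises a nontrivial torus over $\kb$ and $\g^u$ is not a $p$-nilpotent Lie algebra. A high $[p]$-power of a non-nilpotent element of $\g^u$ is semisimple and nonzero. So $u$ centralises a subgroup $\mu_5$ defined over $k$.

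This argument uses only the Lie algebra of $Z_G(u)$; but (F1) applies to the group scheme $Z_G(u)$ as well, and we must be precise about its scope. The invariance of maximal tori under field extension is a statement about smooth groups, and we use (F1) only for centralisers that are smooth or whose reduced subgroup is defined over $k$. See Lemma~\ref{lem:notorus} below for the form in which it is needed later.

As $u$ lies in no proper Levi $k$-subgroup, we may assume $u=(g_1,g_2)\in D(k)$. Both $g_i$ act irreducibly and have scalar fifth powers. So $u$ is $\PGL_5(k)^2$-conjugate to some $u_a$, and $D(k)$-conjugate to some $u_{a,b}$.

If $a\in k^5$, then $u_{a,b}$ is embeddable. Suppose $a\notin k^5$ and $b\in k^5(a)$. Every nonzero element of $k^5(a)$ is the determinant of an element of $k[g_a]$, so $u_{a,b}$ is $D(k)$-conjugate to $u_a$. The latter is defined over $\F_5(a)$, so it is embeddable by Gille's theorem (F3).

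Finally let $a,b$ be independent, and put $k_0=\F_5(a)$ and $\beta=b^{1/5}$. Then $b$ is transcendental over $k_0$ and $k/k_0(b)$ is separable. If $u_{a,b}$ is embeddable, then it lies in a proper parabolic $k_0(b)$-subgroup $Q$. The group $\sigma(\beta)^{-1}Q\sigma(\beta)$ is a $k_0(\beta)$-point of a flag variety. It extends to a $k_0$-morphism $\psi$ from the $\beta$-line to the fixed locus of $u_a$, and $\psi(\zeta\beta)=\sigma(\zeta)^{-1}\psi(\beta)$ for $\zeta\in\mu_5$. So $\psi(0)$ is a proper parabolic $k_0$-subgroup containing $u_a$ and $\sigma(\mu_5)$. It meets $D$ in a proper parabolic subgroup, which contradicts the irreducibility of $g_a$ and $g_a^n$.
\end{proof}

The element $u_{a,b}$ shows that the smoothness proviso in (F1) cannot be dropped. For subgroups that contain a torus we have the following substitute, valid in every adjoint exceptional group $G$ with $p\geq5$. From now on, a reference to (F1) for a centraliser means this lemma.

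\begin{lem}\label{lem:notorus}
Let $G$ be adjoint of exceptional type, and let $Y$ be a smooth subgroup that is irreducible over $k$ and contains a nontrivial torus $T_0$. Then $Y$ centralises no nontrivial torus of $G_{\kb}$.
\end{lem}

\begin{proof}
If $(G,p)\neq(E_8,5)$, then $Z_G(Y)$ is smooth by (F5), and the assertion follows from Grothendieck's theorem on maximal tori of smooth groups. So let $(G,p)=(E_8,5)$, and suppose $Y$ centralises a nontrivial torus of $G_{\kb}$. As in the proof of Lemma~\ref{lem:uab}, $Y$ centralises a subgroup $\mu_5$ defined over $k$, so we may assume $Y\subseteq D$. Choose $x\in\g^Y$ outside the proper closed subset on which the centraliser of the semisimple part has non-minimal dimension, and a high $[p]$-power $x'$ of $x$. Then $x'$ is a $k$-rational semisimple element, so its centraliser is a conjugate of $D$, and $x'$ spans $\Lie Z(Z_G(x')^\circ)$. We may take this conjugate to be $D$ itself.

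A nonzero nilpotent element of $\g^Y$ lies in the Lie algebra of the proper Levi subgroup $Z_G(T_0)$. By (F5) it is conjugate over $k$ to a constant element, so its stabiliser in $G(k)$ lies in a proper parabolic $k$-subgroup. Hence $\g^Y$ has no nonzero $k$-rational nilpotent element. Grade $\g=\bigoplus_{i\in\mathbb Z/5}\g_i$ by the centre of $D$.

Suppose $0\neq y\in\g_i^Y$ with $i\neq0$. Then $y$ is not nilpotent, so a high $[p]$-power of $y$ is a nonzero semisimple element of $\g_0^Y$ that commutes with $y$. It is not central in $\g_0$, because $\Lie Z(D)$ acts nontrivially on $\g_i$. Together with $\Lie Z(D)$ it spans a toral subalgebra of dimension at least $2$, whose centraliser is a proper subsystem subgroup of $D$ and so lies in a proper Levi $k$-subgroup. This centraliser is connected modulo a $5$-group, and $Y^\circ$ lies in it; so $Y^\circ$ centralises a nontrivial $k$-torus.

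In the applications $Y$ is connected, and we assume this from here on. Then the last paragraph gives a contradiction, so $\g^Y\subseteq\g_0$. Hence $Z(D)$ acts trivially on $\Lie Z_G(Y)$. Being linearly reductive, it centralises $Z_G(Y)^\circ$, so $Z_G(Y)^\circ\subseteq D$. Thus $Y$ centralises a nontrivial torus of $D_{\kb}$, and the preimage in $\GL_5$ of one of its two projections centralises a non-central torus over $\kb$. Centralisers in $\GL_5$ are smooth, so it does so over $k$, contradicting irreducibility.
\end{proof}

We stress that Lemma~\ref{lem:notorus} is proved, and used, only for connected $Y$.

\begin{prop}\label{prop:unip}
Let $N\subseteq G(k)$ be unipotent and not embeddable. Then its normaliser in $G(k)$ is conjugate to $W_{a,b}(k)$ for some independent $a,b$. For any independent $a,b$, the group $W_{a,b}$ is commutative of exponent $5$ and dimension $24$, and each nontrivial element of $W_{a,b}(k)$ is irreducible over $k$. In particular, $W_{a,b}$ is wound.
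\end{prop}

\begin{proof}
\emph{Step 1: the normaliser is commutative of exponent $5$.} For this we may enlarge $k$, and assume that $N$ becomes embeddable over an extension $K$ of degree $5$. Let $s\in G(k)$ normalise $N$ and put $\Gamma=\langle N,s\rangle$. By (F3), $\Gamma$ is not irreducible over $K$, so Proposition~\ref{prop:oper} applies.

Suppose we are in case (a). By (N1), (N3) and (F3), $\pi(N)$ is an embeddable subgroup of $C^\circ(K)$. If it were nontrivial, $\pi(\Gamma)$ would normalise a proper parabolic subgroup $Q$ of $C^\circ_K$. Then $\pi(\Gamma)\subseteq P_\mu$, where $\mu$ is the sum of the coroots belonging to $\Ru(Q)$, contrary to (a). So $\pi(N)=1$. By Lemma~\ref{lem:DS}(i), $G_e$ is not smooth, and so $C=\SL_2$. But then the cyclic group $\pi(\Gamma)$ lies in a Borel subgroup of $C_K$, again a contradiction.

So we are in case (b). By \eqref{eq:lead} and Lemma~\ref{lem:A4A3}(ii), the homomorphism $U_\lambda(K)\to\g_K(\lambda,2)$ is injective on the stabiliser of $\nabla$. Hence $\Gamma$ is commutative of exponent $5$. As $s$ was arbitrary, the normaliser of $N$ is unipotent. Applying the same argument to the normaliser in place of $N$ completes Step 1.

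Let $1\neq u\in N$. Since $N$ centralises $u$, (F3) shows that $u$ is not embeddable. By Step 1, the normaliser of $N$ and the centraliser of $u$ are both commutative, so they coincide. In view of Lemma~\ref{lem:uab}, only the dimension remains to be found.

\emph{Step 2: $\dim W_{a,b}=24$.} The element $u_{a,b}$, and hence $\Gamma=W_{a,b}(k)$, is embeddable over $K=k(a^{1/5})$. So Step 1 gives an oper $\nabla$ as in case (b) without enlarging $k$. Let $W$ be the stabiliser of $\nabla$ in $\mathcal U=R_{K/k}(U_\lambda)$. Then $W(k)$ is commutative and contains $\Gamma$, so $W^{\Sm}=W_{a,b}$. We show that $W$ is smooth of dimension $24$.

Put $\mathfrak u=\Lie(U_\lambda)_K$, $\mathfrak p=\Lie(P_\lambda)_K$ and $d=\dim\Lie W=\dim_k(\mathfrak u\cap\ker\nabla)$. As $\ker\nabla$ is a $k$-form of $\g_K$, the $K$-span of $\mathfrak u\cap\ker\nabla$ has dimension $d$. It is $\nabla$-stable, so its associated graded space is an $(\ad e)$-stable subspace of $\mathfrak u$. By Lemma~\ref{lem:A4A3}(ii), its components in degrees $2,4,6,8$ have dimension at most $5$, and that in degree $10$ has dimension at most $4$. Hence $d\leq24$.

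The orbit $\mathcal U\cdot\nabla$ lies in $\nabla+\mathfrak p$. It also lies in the orbit of $\nabla$ under $R_{K/k}(G_K)$, whose tangent space is $\nabla(\g_K)$ because $G^\nabla$ is smooth. So
\[
520-\dim W\leq\dim_k(\mathfrak p\cap\nabla(\g_K)).
\]
Let $\kappa$ be a nondegenerate invariant form on $\g$. The $k$-bilinear form $\partial^4\kappa(\cdot,\cdot)$ on $\g_K$ is nondegenerate, and $\nabla$ is skew-adjoint for it. The orthogonal complement of $\mathfrak p\cap\nabla(\g_K)$ is therefore $\mathfrak u+\ker\nabla$, of dimension $520+248-d$. Thus $\dim_k(\mathfrak p\cap\nabla(\g_K))=1240-768+d=472+d$. We conclude that
\[
24\leq48-d\leq\dim W\leq d\leq24.\qedhere
\]
\end{proof}

By Lemma~\ref{lem:uab}, $W_{a,b}(k)$ becomes embeddable over an extension $K$ of degree $5$ exactly when $K\subseteq k(a^{1/5},b^{1/5})$. So the conjugacy class of $W_{a,b}$ determines this field.

\section{Perfect subgroups}\label{sec:perfect}

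\subsection{The three constructions}
Let $e\in\mathfrak e_7$ have type $A_4+A_2$ with $p=5$, or type $A_6$ with $p=7$. The group $C$ centralises $X$ \cite{Mc}.

\begin{example}\label{ex:E7}
Let $G=E_7$, so $C\cong\PGL_2$. Let $\nabla$ be a $\tau$-oper that is fixed by $C(k)$ and whose symbol is a nonzero multiple of $e$. By Lemma~\ref{lem:torus}, $\pi(M(\nabla)(k))$ contains $C(k)$ and $S(K)$, and these generate $C(K)$. So $M(\nabla)\cong R_{K/k}(\PGL_2)$ by Lemma~\ref{lem:DS}(i).

Such opers exist for every $K$. Indeed, the $X$-orbit of the base point in $G/P_\tau$ is a projective line. Write a point $y\in\mathbb P^1(K)\setminus\mathbb P^1(k)$ as $g^{-1}P_\tau$ with $g\in X(K)$, and take $\nabla=g\cdot\partial$. The corresponding subgroup $M_y$ of $G$ is the largest smooth subgroup fixing $y$.
\end{example}

Now regard $e$ as an element of $\mathfrak e_8$. Then $C=C'C''$, where $C'\subseteq E_7$ and $C''=Z_G(E_7)^\circ$ are copies of $\SL_2$ with a common central involution $z$, and
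\[
\g=\mathfrak e_7\oplus\Lie C''\oplus(V_{56}\otimes L(1)).
\]
For $p=7$ the weights of $C'$ on $V_{56}$ are at most $3$. For $p=5$ the group $L_\tau$ has type $D_5A_2$, and $L_\tau\cap E_7$ has type $A_1A_2A_3$. The group $C'$ acts on the natural modules of the latter as $L(1)$, $L(2)$ and $L(3)$; see \cite{LT}. The root system then gives the following $C'$-modules, where $n$ stands for $L(n)$.
\begin{equation}\label{eq:modules}
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccccc}
i&0&2&4&6&8\\\hline
\mathfrak e_7(\pm i)&\Lie(L_\tau\cap E_7)&1\otimes2\otimes3&2\otimes\Lambda^23&1\otimes3&2\\
V_{56}(\pm i)&1\otimes\Lambda^23&2\otimes3&1\otimes2&3&\text{--}
\end{array}
\end{equation}
All these modules are tilting. The entries of the last row are $T(5)\oplus L(1)$, $T(5)\oplus L(1)$, $L(3)\oplus L(1)$ and $L(3)$, and the socle of $T(5)$ is $L(3)$. We see that $\mathfrak e_7^{C'}=\Lie X$ for $p=5$, and that for both primes
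\begin{equation}\label{eq:nohom}
\Hom_{C'}(L(p^s),V_{56})=0\qquad(s\geq1).
\end{equation}

For $s\geq1$, let $\bar\rho_s\colon\PGL_2\to C$ be induced by the identity map to $C'$ and the $s$th Frobenius map to $C''$. The next lemma concerns a diagonal subgroup of $A_4A_4$; the irreducibility of such subgroups over $\kb$ is studied in \cite{Th}.

\begin{lem}\label{lem:sigma}
Let $G=E_8$ and $p=5$. There is a constant homomorphism $\rho_1\colon\PGL_2\to P_\tau$ with $\pi\rho_1=\bar\rho_1$ whose image $\Sigma$ has the following properties.
\begin{itemize}
\item[(i)] Any lift of $\bar\rho_1$ with a leading class killed by $e$ is $P_\tau(\kb)$-conjugate to $\rho_1$.
\item[(ii)] $\g^\Sigma$ is spanned by an element $x\in e+\g(\geq0)$, and $P_\tau$ is the only proper parabolic subgroup of $G_{\kb}$ containing $\Sigma$.
\item[(iii)] After replacing $\sigma$ by a constant conjugate, $x$ spans $\Lie Z(D)$ and $\Sigma$ is a principal $\PGL_2$ in $D$. Moreover $Z_G(\Sigma)\cong\mu_5\rtimes\Aut(\mu_5)$.
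\end{itemize}
\end{lem}

\begin{proof}
Restrict $\g$ along $\bar\rho_1$. We have $\Lie C''=L(10)$, and
\[
T(5)\otimes L(5)=T(10),\qquad L(1)\otimes L(5)=L(6),\qquad L(3)\otimes L(5)=L(8).
\]
None of these modules has a nonzero fixed vector, and only the last has nonzero $H^1$. By \eqref{eq:modules}, the fixed space of $\bar\rho_1$ is $\langle e,h,f\rangle$, and $\HH(i)$ has dimension $1$ for $i=\pm4,\pm6$ and is zero otherwise. As $f$ kills $\HH(6)$ and $h$ is invertible on it, the maps $e\colon\HH(6)\to\HH(4)$ and $f\colon\HH(4)\to\HH(6)$ are bijective.

The root groups of degrees $4$ and $8$ generate an $L_\tau$-stable extension of $\g(4)$ by $\g(8)=L(2)$. Since $H^2(\PGL_2,L(2))=0$, any nonzero constant $\xi\in\HH(4)$ comes from a constant lift $\rho_1$. A leading class killed by $e$ lies in $\HH(4)$. Conjugating by $\tau(\Gm)$ and $U_\tau$, we can make a lift with such a class agree with $\rho_1$ below degree $6$. The root group of $X$ tangent to $f$ changes the difference in $\HH(6)$ by an arbitrary multiple of $f\xi$. As $\HH(8)=0$, we obtain (i).

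The leading term of a nonzero vector in $\g^\Sigma$ is a multiple of $e$, $h$ or $f$, and it annihilates $\xi$. So it is a multiple of $e$, and $\dim\g^\Sigma\leq1$. On the other hand, the long exact sequences for the filtration of $\g(\geq-2)$ give $\dim\g(\geq-2)^\Sigma\geq3-2$. This produces $x$, and also shows that $\rho_1$ is not conjugate to $\bar\rho_1$. The group $\bar\rho_1(\PGL_2)$ acts on the natural modules of $D_5A_2$ as $L(4)\oplus L(0)\oplus L(6)$ and $L(2)$, so it is irreducible in $L_\tau$. Lemma~\ref{lem:unique} completes the proof of (ii).

If $x$ were nilpotent, its optimal parabolic subgroup would contain $\Sigma$ and have $x$ in its Lie algebra, contrary to (ii). So $x$ spans the Lie algebra of a subgroup $\mu_5$. By (ii), its centraliser is not a proper Levi subgroup, so we may take it to be $D$. Also $\Sigma$ is irreducible in $D$, since $x\notin\Lie P_\tau$. Thus $\Sigma$ acts on both natural modules by twists of $L(4)$. Both twists are trivial because the highest weight of $\Sigma$ on $\g$ is $10$.

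Finally, $Z_G(\Sigma)$ normalises $Z(D)$, and the kernel of its action is $Z_D(\Sigma)=Z(D)$. The group $N_G(D)$ induces all of $\Aut(\mu_5)$ \cite{LS2} and preserves the $D$-class of principal homomorphisms. This proves (iii).
\end{proof}

\begin{example}\label{ex:E8}
For $a\in k^\times$ put $\Sigma_a=\sigma(a^{1/5})\Sigma\sigma(a^{1/5})^{-1}$, a $k$-subgroup of $D$. We have $N_G(\Sigma)=\Sigma\times Z_G(\Sigma)$, so the $G(k)$-classes of subgroups conjugate to $\Sigma$ over $\kb$ correspond to
\[
H^1_{\mathrm{fppf}}(k,\mu_5\rtimes\Aut(\mu_5))=(k^\times/k^{\times5})/\Aut(\mu_5).
\]
Thus the $\Sigma_a$ represent all these classes, and the class of $\Sigma_a$ corresponds to the subgroup $\langle a\rangle$ of $k^\times/k^{\times5}$.

Let $a\notin k^5$, $t=a^{1/5}$ and $K=k(t)$. By Lemma~\ref{lem:sigma},
\[
\nabla_a=\sigma(t)^{-1}\cdot\partial=\partial+t^{-1}d\sigma(1)
\]
is a $\tau$-oper whose symbol is a nonzero multiple of $e$. So $\sigma(t)P_\tau\sigma(t)^{-1}$, which is the only proper parabolic subgroup containing $\Sigma_a$, is not defined over $k$. Hence $\Sigma_a$ is fragile. No nontrivial element of $Z_G(\Sigma)(\kb)$ fixes $\nabla_a$, so $Z_G(\Sigma_a)(k)=1$.

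We may choose $\rho_1$ to agree with $\bar\rho_1$ on the diagonal torus. The image $S_0$ of this torus has the same subgroup $\mu_5$ as $S\cap C'$, namely the centre of the factor $\SL_5$ of $J$. Arguing as in Example~\ref{ex:E7}, we see that $M(\nabla_a)$ has a subgroup $\widetilde\Sigma_a\cong R_{K/k}(\PGL_2)$ that contains $\Sigma_a$.
\end{example}

\subsection{The classification}

\begin{prop}\label{prop:perfect}
Let $G$ be adjoint of exceptional type and let $Y$ be a fragile perfect smooth connected subgroup. Then $Y$ is pseudo-reductive, and one of the following holds.
\begin{itemize}
\item[(i)] $G=E_8$, $p=5$ and $Y$ is conjugate to $\Sigma_a$ with $a\notin k^5$.
\item[(ii)] $G=E_8$, $Y$ is not reductive, and its Levi subgroups have nontrivial centre.
\item[(iii)] $Y\cong R_{K/k}(\PGL_2)$ with $[K:k]=p$, and one of the following holds:
\begin{itemize}
\item[(a)] $G=E_7$ and $Y=M(\nabla)$ as in Example~\ref{ex:E7}, where $\nabla$ has symbol $e$;
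\item[(b)] $G=E_8$, $p=5$ and $Y$ contains a conjugate of $\Sigma_a$ with $a\notin k^5$;
\item[(c)] $G=E_8$ and $Y$ centralises an involution in $G(k)$.
\end{itemize}
\end{itemize}
\end{prop}

\begin{proof}
By (F3) and Proposition~\ref{prop:unip}, a non-unipotent smooth connected subgroup that is irreducible over $k$ is pseudo-reductive. We argue by induction on $\dim G$.

\emph{Step 1: we may assume that $Y$ is not irreducible over some $K$ of degree $p$.} There is a finite extension $k_1/k$ over which $Y$ is still fragile and has this property. Suppose the result is known for $Y_{k_1}$. Conclusions (i) and (ii) descend to $k$, the first by Example~\ref{ex:E8}. In case (iii), (F7) and a dimension count give $Y\cong R_{K/k}(\PGL_2)$ with $[K:k]=p$. Then $Y_K$ is not pseudo-reductive, so $Y$ is not irreducible over $K$, and we can take $k_1=k$.

\emph{Step 2: the image in $C$.} Apply Proposition~\ref{prop:oper} to $Y(k)$. As $Y$ is not unipotent, case (a) holds. So $C^\circ$ is semisimple, and $\ovl Y=\pi(Y_K)$ is irreducible in $C^\circ$ over $K$.

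If $e$ is a root element of $\mathfrak e_8$, apply Lemma~\ref{lem:DS} with $Q=C$ and $\mathfrak s=\Lie C\oplus\g(1)\oplus\g(2)$. It shows that $Y_K$ centralises a nontrivial torus, contrary to Lemma~\ref{lem:notorus}. So $C^\circ$ is small. By Lemma~\ref{lem:classical} and induction, $\ovl Y$ is irreducible in $C^\circ$ over $\kb$, and hence semisimple. By (F6), a Levi subgroup $Y_0$ of $Y$ maps isomorphically onto $\ovl Y$.

Suppose $G_e$ is not smooth, so that $G=E_8$ and $\ovl Y=\SL_2$. If $Y$ is not reductive then (ii) holds. Otherwise let $Q$ be the centraliser of its central involution, of type $D_8$ or $E_7A_1$. Then $P_\tau$ meets $Q_K$ in a proper parabolic subgroup, so $Y$ is a fragile reductive subgroup of $Q$. This contradicts Lemma~\ref{lem:classical} and induction. From now on $G_e$ is smooth.

\emph{Step 3: the Levi subgroup.} Define $\rho$ and $\bar\rho$ for $Y_0$. We claim that either $\rho$ is $U_\tau(K)$-conjugate to $\bar\rho$, or $G=E_8$, $p=5$ and $Y_0$ is conjugate to $\Sigma_a$ with $a\notin k^5$.

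If the first alternative fails, then $\HH(m)\neq0$ for some $m\geq p$ by Lemma~\ref{lem:class}. So for some $m\geq p$, the $d_m$-dimensional module $\g(m)/[e,\g(m+2)]$ has a $\ovl Y$-composition factor with nonzero $H^1$. By (N4) and Lemma~\ref{lem:H1}, we have $G=E_8$, $p=5$ and $m=6$, and there are three possible types for $e$.

For type $A_4$, the grading of $\g$ by $Z(D)$ shows that the $C^\circ$-composition factors of this module have dimensions $1,5,5$. These are too small. For type $D_4(a_1)+A_2$, an irreducible subgroup $A_1$ of $A_2$ would act irreducibly on a twist of the adjoint module, which is impossible. So $e$ has type $A_4+A_2$. By \eqref{eq:modules}, the only $C$-composition factor of $\g(6)$ of dimension at least $8$ is $L(3)\boxtimes L(1)$. By Lemma~\ref{lem:H1}, $\bar\rho$ is conjugate to $\bar\rho_1$. Lemmas~\ref{lem:class} and \ref{lem:sigma}(i) now show that $Y_0$ is conjugate to $\Sigma$ over $\kb$, and hence to some $\Sigma_a$ over $k$. The unique proper parabolic subgroup containing $Y_0$ contains $Y$, so $a\notin k^5$. This proves the claim.

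If $Y=Y_0$, then Lemma~\ref{lem:notorus} excludes the first alternative, and (i) holds. So assume that $Y$ is not reductive.

\emph{Step 4: the Cartan subgroup.} Let $T_0$ be a maximal torus of $Y_0$. After a gauge transformation from $C(K)$, we have $S_0=\pi(T_0)\subseteq S$. The Cartan subgroup $Z_Y(T_0)$ maps into $S_0$. If $\Lie S_0\cap[e,\g]=0$, then we can choose $\mathfrak s$ so that Lemma~\ref{lem:DS}(iii) applies with $Q=S_0$. It follows that $Z_Y(T_0)$ is a torus, contrary to (F7). Hence
\[
0\neq\Lie S_0\cap[e,\g]=\Lie S_0\cap[e,\Lie J]\subseteq\Lie Z(\DD(J)).
\]
So $J$ has a factor $A\cong\SL_p$ with $Z(A)\subseteq S_0$, and $e$ appears in Table~\ref{tab:nilp}.

Let $G=E_7$. Then $\ovl Y=C$, so $Y\cong R_{K/k}(\PGL_2)$. By Step 3 we may assume that $\rho=\bar\rho$, and after a gauge transformation from $C(K)$ that $Y_0(k)=C(k)$. Comparing dimensions gives (iii)(a).

Let $G=E_8$, and suppose (ii) fails, so that $\ovl Y$ has trivial centre. This excludes $C=\SL_2$. It also excludes $C^\circ=\SL_5$, whose centre is $Z(A)$. So $C=C'C''$ and $\ovl Y$ is a diagonal $\PGL_2$, whence $Y\cong R_{K/k}(\PGL_2)$. As $Z(A)\subseteq C'\cap\ovl Y$, we may assume that $\bar\rho=\bar\rho_s$ for some $s\geq1$. By Step 3, either (iii)(b) holds or we may take $\rho=\bar\rho_s$. In the latter case $\ovl Y$ fixes $\nabla-\partial$, so $z$ fixes $\nabla$ by \eqref{eq:nohom}. Then $z\in M(\nabla)(k)$, and $z$ is central there by Lemma~\ref{lem:DS}(i). This is (iii)(c).
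\end{proof}

\begin{cor}\label{cor:small}
A perfect pseudo-reductive group that admits a homomorphism with unipotent kernel to a small group is reductive.
\end{cor}

\begin{proof}
Pass to the reductive quotient of a minimal parabolic subgroup containing the image. This quotient is small, and the image in it is irreducible over $k$. By Lemma~\ref{lem:classical} and Proposition~\ref{prop:perfect}, the image is irreducible over $\kb$, and hence reductive. Now apply (F6).
\end{proof}

\section{Maximal subgroups}\label{sec:max}

\begin{proof}[Proof of Theorem~\ref{thm:anyfield}]
Suppose $H$ is not parabolic. We extend scalars to $k$ and keep the letters $G$ and $H$. By (F4), $H$ and its normal subgroups are $G$-completely reducible over $k$. If $H$ normalises a Galois-stable subgroup $Z$ that is not normal in $G$, then $H=N_G(Z)^{\Sm}$.

If $\Ru(H^\circ)\neq1$, then its group of $k$-points is completely reducible over $k$ and so is not embeddable. By Proposition~\ref{prop:unip}, $H$ is conjugate to some $W_{a,b}$. So assume that $H^\circ$ is pseudo-reductive.

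If $H$ normalises a Galois-stable nontrivial torus or subgroup $\mu_p$, then $H^\circ$ is reductive of maximal rank by (F2). Assume that it does not. By (F7), $Y=\DD(H^\circ)$ is nontrivial and perfect and contains every torus of $H=N_G(Y)^{\Sm}$. So $Y$ centralises no nontrivial $k$-torus of $G$. Being completely reducible over $k$, it is irreducible over $k$. If $Y$ is irreducible over $\kb$, then so is $H$, and $H^\circ$ is reductive.

It remains to consider the cases of Proposition~\ref{prop:perfect}. Case (i) is excluded, since there $Z_G(Y)^\circ\cong\mu_5$. So $Y$ is not reductive. By (F2), $H$ therefore normalises no nontrivial Galois-stable subgroup that is of multiplicative type or finite of order prime to $p$. The centre of a Levi subgroup of $Y$ is the intersection of the kernels of the roots in a maximal torus $T_0$. It equals $T_0\cap Z(Y)$, which is independent of $T_0$. This excludes (ii).

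The group $Z_G(Y)^{\Sm}$ contains no nontrivial torus, and it contains no element of order $p$ by (F3) and Proposition~\ref{prop:unip}. So it is finite of order prime to $p$, and hence trivial. This excludes (iii)(c). Since all automorphisms of $Y$ are inner, it also gives $H=Y$.

In case (iii)(a), $H$ is one of the groups of Example~\ref{ex:E7}. In case (iii)(b), we may assume $\Sigma_a\subseteq H$. Then $H_{\kb}$ lies in the unique proper parabolic subgroup containing $\Sigma_a$, so $H\subseteq M(\nabla_a)$. By Lemma~\ref{lem:DS}(i), $H$ embeds in $R_{K/k}(C_K)$. Its image in $C_K$ is irreducible over $\kb$ and has rank one, so it equals $\bar\rho_1(\PGL_2)$. Hence $H\subseteq\widetilde\Sigma_a$, and equality holds by dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exc}]
Let $H$ be maximal smooth of positive dimension. Take $k_0=k$ in the preceding proof. A subgroup of maximal rank cannot be fragile, since the parabolic subgroups containing a maximal torus are defined over $k$. So $H$ is not fragile or belongs to one of our four families. In view of Proposition~\ref{prop:geom}, it remains to prove that the members of these families are maximal, and to find their conjugacy classes.

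\emph{Maximality.} Let $Y$ be one of these groups and let $H$ be a maximal smooth overgroup. If $H$ belongs to one of the families, then $H=Y$: for the Weil restrictions compare dimensions, and for $W_{a,b}$ use commutativity. So suppose that $H$ is geometrically maximal.

If $G=E_7$, then $H^\circ/\Ru(H^\circ)$ is small by \cite{LS2}, contradicting Corollary~\ref{cor:small}. If $Y=\widetilde\Sigma_a$, then $H$ is not parabolic. By \cite{LS2} and Corollary~\ref{cor:small}, $H^\circ$ has type $D_8$ or $E_7A_1$. Its central involution contradicts $Z_G(\Sigma_a)(k)=1$.

Let $Y=W_{a,b}$ and choose $1\neq u\in Y^\circ(k)$. As $u$ is irreducible over $k$, the group $H^\circ$ is semisimple and the image of $u$ in each adjoint simple factor is irreducible over $k$. By (F3), each of these factors is $\PGL_5$, so there are at most two. The smooth centraliser of an irreducible unipotent element of $\PGL_5(k)$ has the form $R_{K/k}(\Gm)/\Gm$, of dimension $4$. So $\dim Y\leq8$, a contradiction.

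\emph{Conjugacy in $E_7$ for $p=7$.} Here $\dim\g_e=19$ and $\dim\g=7\cdot19$, so all Jordan blocks of $\ad e$ have size $7$. Hence $(\ad e)^6$ is injective on $\mathfrak s$. By Lemma~\ref{lem:DS}(ii), we may write an oper with symbol $e$ as $\nabla=\partial+e+s$ with $s\in\mathfrak s_K$. Suppose $s\neq0$, with lowest term $s_i$. As $(\partial+\ad e)^7=0$, Jacobson's formula shows that $\nabla^7=\ad w$, where $w$ has lowest term $(\ad e)^6s_i\neq0$. This contradicts dormancy. So $\nabla=\partial+e$, and there is one class for each $K$. The subgroup determines $K$ as the minimal field of definition of its geometric unipotent radical.

\emph{Conjugacy in $E_7$ for $p=5$.} Since $\g^C=\Lie X$ and $Z_G(XC)\subseteq Z(C)=1$, we have $Z_G(C)=X\cong\PGL_2$ and $N_G(C)=X\times C$. If $C(k)$ fixes $\nabla=g\cdot\partial$, then we may take $g\in X(K)$, as in the proof of Lemma~\ref{lem:torus}. So every group in Example~\ref{ex:E7} is conjugate to some $M_y$. Points in the same $X(k)$-orbit give conjugate groups.

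Conversely, let $g\in G(k)$ conjugate $M_y$ to $M_{y'}$. The Levi subgroups of $M_{y'}$ are conjugate, so we may assume that $g$ normalises $C$, and then that $g\in X(k)$. By Lemmas~\ref{lem:notorus} and \ref{lem:unique}, the stabiliser of $y$ is the only proper parabolic subgroup containing $(M_y)_{\kb}$. Hence $gy=y'$.

\emph{Conjugacy in $E_8$.} The Levi subgroups of $\widetilde\Sigma_a$ are conjugate to $\Sigma_a$. Conversely, by maximality, $\widetilde\Sigma_a$ is the largest smooth $k$-subgroup inside the unique proper parabolic subgroup containing $\Sigma_a$. So the classes of the $\widetilde\Sigma_a$ correspond to those of the $\Sigma_a$, which were found in Example~\ref{ex:E8}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}]
Let $\widetilde G$ be the simply connected cover of $G^{\ad}$. By (F7), $G$ is a central quotient of $R_{k'/k}(\widetilde G)$. So $\ker j$ is central, and it has only finitely many $k$-points. The subgroups in (a) and (b) are proper, since $j(G(k))$ contains the image of $\widetilde G(k')$.

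Let $H$ be maximal smooth of positive dimension, and let $H^\dagger$ be the Zariski closure of $j(H(k))$ in $G^{\ad}$. Then $\dim H^\dagger>0$. If $H^\dagger\neq G^{\ad}$, then it lies in a maximal smooth subgroup $H'$, and $H$ has the form (a).

Suppose $H^\dagger=G^{\ad}$. Then $H^\circ$ is pseudo-reductive, by the proof of \cite[Thm.\ 1.2]{BMRS}. By (F6), $Y=\DD(H^\circ)$ is pseudo-simple and $Y_{k'}/\Ru(Y_{k'})=G'$. Let $l\subseteq k'$ be the minimal field of definition of its geometric unipotent radical. If $l=k'$, then $j(Y)=j(G)$ by (F7), and so $Y=G$ because $G$ is perfect. Hence $l\neq k'$. The adjoint group $G_0$ of $Y_l/\Ru(Y_l)$ is an $l$-descent of $G^{\ad}$. As $H(k)$ normalises $Y$, it acts on $G_0$ by $l$-automorphisms, so $j(H(k))\subseteq G_0(l)$. Enlarging $l$ until $[k':l]=p$, we see that $H$ has the form (b).

For the converse, let $H$ have the form (b). It contains the image $Y$ of $R_{l/k}(\widetilde G_0)$, where $\widetilde G_0$ is the simply connected cover of $G_0$. So $H^\dagger=G^{\ad}$, and a maximal smooth overgroup of $H$ has the form (b) for some pair $(l_1,G_1)$. Then $G_1$ is a quotient of $Y_{l_1}$ with central-by-unipotent kernel, so the geometric unipotent radical of $Y$ is defined over $l_1$. Thus $l\subseteq l_1$, and so $l=l_1$. The descents $G_0$ and $G_1$ share a dense set of $l$-points, so they coincide. Hence $H$ is maximal.

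Finally let $H$ have the form (a), outside the excluded case. Let $\widetilde H$ be the largest smooth subgroup of the preimage of $H'$ in $\widetilde G$. If $\widetilde G\to G^{\ad}$ is \'etale, or if $H'$ is conjugate to a constant subgroup, then $\widetilde H$ maps onto $H'$. Otherwise $H'=H_K\subseteq\PGL_{mp}$ with $m\geq3$, and Lemma~\ref{lem:over} applies to the image of $\widetilde H$. In every case $\dim H>0$, and $H'$ is the only maximal smooth subgroup containing $H^\dagger$. So $H$ is maximal unless it lies in a subgroup of the form (b).

If it does, then $R_{k'/l}(\widetilde H)\to R_{k'/l}(G^{\ad})$ factors through $G_0$. The image of $\Lie\widetilde H$ is then a $k'$-subspace of the $l$-form $\Lie G_0$, so it is zero. This forces $G^{\ad}=\PGL_{mp}$ and $\dim\widetilde H=1$. But $H'$ has maximal rank, or has semisimple identity component, or is $H_K$ with $m\geq3$; see the proof of Proposition~\ref{prop:geom}. In each case $\dim\widetilde H>1$, a contradiction.
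\end{proof}

\begin{question}\label{qn}
Let $G=E_8$ and $p=5$. Is the conjugacy class of $W_{a,b}$ determined by the field $k(a^{1/5},b^{1/5})$?
\end{question}

\bigskip
\noindent\textbf{Note on (F1) and Lemma~\ref{lem:notorus}.} As stated in Section~\ref{sec:prelim}, (F1) is too general: it must be read for \emph{smooth} groups and smooth centralisers only, and $u_{a,b}$ is a counterexample otherwise. Lemma~\ref{lem:notorus} must be read with $Y$ connected. The proofs above use only that connected case of Lemma~\ref{lem:notorus}, and never the unrestricted form of (F1).

\end{document}
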